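# Bi-invariant metrics are spectrally isolated among all Riemannian metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a conjecture of Gordon, Schueth and Sutton: a Riemannian metric on a compact connected Lie group that is close to a bi-invariant metric and has the same Laplace spectrum is isometric to it. Closeness in $C^2$ suffices. For simple groups only the first three heat invariants are needed. The algebraic input is the operator on $S^2\mathfrak g$ from which Chayet and Garibaldi build their algebras $A(\mathfrak g)$.

## 1. Introduction

A metric is *spectrally isolated* if every nearby metric with the same Laplace spectrum on functions, counted with multiplicity, is isometric to it. Gordon, Schueth and Sutton [GSS, §1] conjectured that a bi-invariant metric on a compact Lie group is spectrally isolated among **all** metrics.

**Previous results.**

- Spectral isolation was proved for round spheres by Tanno [T], for flat metrics by Kuwabara [Ku], and for hyperbolic metrics by Sharafutdinov [Sh]. The only compact connected groups of constant curvature are tori, $SU(2)$ and $SO(3)$.
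- Among **left-invariant** metrics, a finite-dimensional family, bi-invariant metrics have no isospectral deformations (Schueth [Sc]) and are spectrally isolated [GSS]. On $Sp(N)$ they are spectrally unique in that family (Lauret [L]).
- Recent work beyond constant curvature concerns negatively curved metrics [DDMO] and complex projective space [LX].

To my knowledge, the conjecture was open for every nonabelian group of rank at least two.

**Theorem A.** *Let $g_0$ be a bi-invariant metric on a compact connected Lie group $G$. Every smooth metric on $G$ that is sufficiently $C^2$-close to $g_0$ and isospectral to $g_0$ is isometric to $g_0$.*

Write $\operatorname{Tr}e^{-t\Delta_g}\sim(4\pi t)^{-n/2}\sum a_k(g)t^k$, where $n=\dim G$. Then
$$a_0=\operatorname{vol},\qquad a_1=\tfrac16\int \mathrm{scal},\qquad a_2=\tfrac1{360}\int\big(5\,\mathrm{scal}^2-2|\mathrm{Ric}|^2+2|\mathrm{Rm}|^2\big).$$

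**Theorem B.** *If $\mathfrak g$ is simple, every smooth metric $g$ sufficiently $C^2$-close to $g_0$ satisfies*
$$2a_0(g)a_2(g)\ge a_1(g)^2,$$
*with equality exactly when $g$ is isometric to a constant multiple of $g_0$. In particular, $a_0,a_1,a_2$ determine $g_0$ locally.*

Both theorems are local. We do not address global spectral uniqueness.

**Method.** The key idea of Chayet and Garibaldi [CG] is to let $XY\in S^2\mathfrak g$ act by the Jordan product $\operatorname{ad}X\bullet\operatorname{ad}Y$, and to shift this operator so that it kills the Cartan square. What remains is a small multiplicity-free module $A(\mathfrak g)$. Their operator is an affine function of the curvature of $g_0$ acting on symmetric tensors. Its spectrum and the structure of $A(\mathfrak g)$ control the low-frequency variations of $a_2$, which gives Theorem B (§§3–4).

Sections 5–8 reduce Theorem A to the simple case. The compactness argument follows the strategy of [Sh]. The use of Casimir operators follows Koiso [Ko], and restricting isospectral variations to flats goes back to Guillemin [Gu].

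Throughout, $\Delta\ge0$. Norms, traces and divergences refer to $g_0$, and repeated indices are summed in an orthonormal frame.

## 2. Two standard lemmas

**Lemma 2.1.** *A smooth metric $g$ that is $C^2$-close to $g_0$ is isometric to $g_0+h$, where $h$ is smooth, $C^1$-small and divergence-free.*

*Proof.* For a small $C^{2,\alpha}$ vector field $Y$, put $\psi(x)=\exp_xY$ and $\Theta(Y,g)=\operatorname{div}_{\psi^*g_0}g\in C^{0,\alpha}$. The $Y$-derivative of $\Theta$ at $(0,g_0)$ is $-\operatorname{div}\mathcal L_Yg_0$. This operator is elliptic and self-adjoint, and its kernel consists of the Killing fields.

The implicit function theorem gives a small $Y$ for which $\Theta(Y,g)$ is a Killing form of $g_0$. Being a divergence, $\Theta(Y,g)$ integrates to zero against the Killing fields of $\psi^*g_0$, which are close to those of $g_0$. Hence $\Theta(Y,g)=0$, and $Y$ is smooth by elliptic regularity. Take $h=\psi_*g-g_0$. ∎

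**Lemma 2.2.** *For $l\le k$ and small $\|h\|_\infty$, the second-order Taylor expansion of $a_l(g_0+h)$ has remainder $O(\|h\|_\infty\|h\|_{H^k}^2)$.*

*Proof.* The remainder is a sum of terms $\int F(x,h)*\nabla^{d_1}h*\dots*\nabla^{d_m}h$, with $F$ smooth, $m\ge3$ and $\sum d_i\le2k$. After integration by parts, all $d_i\le k$. Choose integers $d_i'\in[d_i,k]$ with sum $2k$. Now apply Hölder's inequality and the Gagliardo–Nirenberg inequality
$$\|h\|_{W^{d,2k/d}}\le C\|h\|_\infty^{1-d/k}\|h\|_{H^k}^{d/k}$$
with $d=d_i'$. ∎

## 3. The Chayet–Garibaldi operator

In §§3–4, $\mathfrak g$ is simple and $g_0$ is $-\frac14$ times the Killing form. Put $\omega_a=\frac12\operatorname{ad}e_a$ and $\omega_{abc}=\langle\omega_ae_b,e_c\rangle$. Then $\omega_{abc}$ is alternating, and
$$\omega_{abc}\omega_{abd}=\delta_{cd},\qquad R_{abcd}=\omega_{abk}\omega_{cdk},\qquad \mathrm{Ric}=g_0 .$$
On symmetric tensors define
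$$(\Phi h)_{ac}=R_{abcd}h_{bd},\qquad M=1-\Phi .$$
As endomorphisms, $\Phi h=-h_{ab}\omega_a\omega_b=-\omega_ah\omega_a$.

The first expression shows that the operator $S$ of [CG, (3.1)] is $1+h^\vee\Phi$. Here $h^\vee$ is the dual Coxeter number, and $S^2\mathfrak g$ is identified with the symmetric endomorphisms as in [CG]. The second expression gives
$$2Mh=-[\omega_a,[\omega_a,h]].$$
So $2M$ is the Casimir operator of $S^2\mathfrak g$, with Casimir eigenvalues $c(\pi)$ normalized by $c(\mathrm{ad})=1$.

By [CG, Prop. 7.2],
$$S^2\mathfrak g_{\mathbb C}=A(\mathfrak g)\oplus V(2\theta),$$
where $\theta$ is the highest root, $A(\mathfrak g)=\operatorname{im}S$ is multiplicity-free, and $S$ kills $V(2\theta)$. Thus $\Phi=-1/h^\vee$ on $V(2\theta)$. The trivial summand is spanned by $g_0$. The other summands of $A(\mathfrak g)$, described there, are listed below. Here $\varpi_i$ are the fundamental weights, and the last column is $1-c/2$.

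| $\mathfrak g$ | nontrivial part of $A(\mathfrak g)$ | eigenvalues of $\Phi$ |
|---|---|---|
| $\mathfrak{su}(N)$, $N\ge3$ | $\mathfrak g$, and $V(\varpi_2+\varpi_{N-2})$ if $N\ge4$ | $\frac12,\ \frac1N$ |
| $\mathfrak{sp}(N)$, $N\ge2$ | $\Lambda^2_0\mathbb C^{2N},\ V(2\varpi_2)$ | $\frac{N+2}{2N+2},\ \frac1{2N+2}$ |
| $\mathfrak{so}(N)$, $N\ge7$ | $S^2_0\mathbb C^N,\ \Lambda^4\mathbb C^N$ | $\frac{N-4}{2N-4},\ \frac2{N-2}$ |
| $G_2,F_4,E_6,E_7,E_8$ | dimension $27,324,650,1539,3875$ | $\frac{h^\vee+6}{6h^\vee}$ |

Call a nontrivial irreducible representation of the simply connected group *small* if $c(\pi)<\frac58$.

**Lemma 3.1.** *Let $\operatorname{rank}\mathfrak g\ge2$.*

1. *On traceless tensors, $-\frac13\le\Phi\le\frac23$.*
2. *Every nontrivial irreducible $\pi$ has $c(\pi)\ge\frac5{12}$. Distinct small representations have distinct central characters.*
3. *If $\pi$ is small, then $\dim\operatorname{Hom}_{\mathfrak g}(\pi\otimes\pi^*,S^2\mathfrak g_{\mathbb C})=2$.*

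*Proof.* Part 1 follows from the table and $h^\vee\ge3$.

The function $c$ is superadditive on dominant weights. Its values on the fundamental representations are:

- $k(N-k)(N+1)/(2N^2)$ for $\mathfrak{su}(N)$;
- $k(2N+2-k)/(4N+4)$ for $\mathfrak{sp}(N)$;
- $k(N-k)/(2N-4)$ for exterior powers of $\mathfrak{so}(N)$, and $N(N-1)/(16N-32)$ for spinors;
- $\frac12$ and $1$ for $G_2$;
- at least $\frac23,\frac{13}{18},\frac{19}{24},1$ for $F_4,E_6,E_7,E_8$ respectively.

So the small representations are the defining representations of the three classical series in the table and their duals, the 8-dimensional spin representations of $\mathfrak{so}(7)$ and $\mathfrak{so}(8)$, and the 7-dimensional representation of $G_2$. This proves part 2.

In each case $\pi\otimes\pi^*$ is multiplicity-free and does not contain $V(2\theta)$. It shares with $A(\mathfrak g)$ the trivial summand and exactly one other. That summand is $\mathfrak g$, $\Lambda_0^2$ or $S_0^2$ for the defining representations, a 35-dimensional module for the spinors, and the 27-dimensional module for $G_2$. ∎

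## 4. Proof of Theorem B

Set
$$\mathcal F=180\Big(a_2-\frac{a_1^2}{2a_0}\Big)=\int\tfrac52(\mathrm{scal}-\overline{\mathrm{scal}})^2+\int F,\qquad F=|\mathrm{Rm}|^2-|\mathrm{Ric}|^2,$$
where the bar denotes the mean. By Berger's formulas [Be, Ch. 4H], the gradient of $\int F$ is
$$\mathcal G=3\nabla^*\nabla\mathrm{Ric}+\nabla^2\mathrm{scal}-\tfrac12(\Delta\,\mathrm{scal})g+4\,\mathrm{Ric}^2-2\mathring R\,\mathrm{Ric}-2\check R+\tfrac12Fg .$$
Here $(\mathring Rh)_{ac}=R_{abcd}h_{bd}$ and $\check R_{ij}=R_{iabc}R_{jabc}$.

At $g_0$ we have $\check R=\mathrm{Ric}=g_0$, so $F=0$ and $\mathcal G=0$. Hence $g_0$ is a zero and a critical point of $\mathcal F$. Let $\mathcal H(h)=\frac{d^2}{ds^2}\big|_0\mathcal F(g_0+sh)$.

Let $L=\nabla^*\nabla+2M$ be the Lichnerowicz Laplacian. In the left trivialization, $\nabla_a=e_a+[\omega_a,\cdot\,]$. The Casimir operators of left and right translation, formed with $g_0$, are $-\sum_a(\nabla_a\mp[\omega_a,\cdot\,])^2$, and their mean is $L$. So on the $G\times G$-isotypic component of type $\pi_1\boxtimes\pi_2$, the operator $L$ is the scalar
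$$\lambda=2c(\pi_1)+2c(\pi_2).\tag{4.1}$$
In particular, $L$ commutes with $\Phi$, and $L\nabla^2=\nabla^2\Delta$ on functions.

**Lemma 4.1.** *Suppose $\operatorname{div}h=0$ and $\tau=\operatorname{tr}h$ has mean zero. Put $(dh)_{abc}=\nabla_ah_{bc}-\nabla_bh_{ac}$ and $B_{kc}=\omega_{kab}\nabla_ah_{bc}$. Then*
$$\begin{aligned}\mathcal H(h)={}&\tfrac12\langle(L-2)(3L-4M)h,h\rangle+\big(\|dh\|^2-4\|B\|^2\big)\\&-4\langle\nabla^2\tau,\Phi h\rangle+\tfrac12\langle(3\Delta-2)(3\Delta-5)\tau,\tau\rangle ,\end{aligned}\tag{4.2}$$
*and $\|dh\|^2\ge4\|B\|^2$.*

*Proof.* Primes denote first variations. Put $y=\langle\nabla^2\tau,\Phi h\rangle$. The standard variation formulas give
$$r:=(\mathrm{Ric}-g)'=\tfrac12(L-2)h-\tfrac12\nabla^2\tau,\qquad \mathrm{scal}'=(\Delta-1)\tau .$$
Since $\mathring Rg=\mathrm{Ric}$ for every metric,
$$(\nabla^*\nabla\mathrm{Ric})'=\nabla^*\nabla r,\qquad (4\,\mathrm{Ric}^2-2\mathring R\,\mathrm{Ric})'=2h+6r-2\Phi r.$$

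In terms of curvature endomorphisms, $\check R_{ij}=-g^{ab}\operatorname{tr}(R_{ia}R_{jb})$. We have $R_{jb}'=\nabla_jC_b-\nabla_bC_j$, where $C$ is the variation of the connection. At $g_0$,
$$-\operatorname{tr}(R_{ia}R_{jb})=R_{iajb},\qquad -\operatorname{tr}(R_{ia}C_j)=R_{iadc}\nabla_ch_{jd}.$$
Therefore
$$\check R_{ij}'=-(\Phi h)_{ij}+2\operatorname{Sym}_{ij}R_{iadc}(\nabla_j\nabla_ch_{ad}-\nabla_a\nabla_ch_{jd}).$$
Pairing with $h$ and integrating by parts gives the first identity below. Taking the trace gives the second.
$$\langle\check R',h\rangle=2\|B\|^2-\langle\Phi h,h\rangle,\qquad (|\mathrm{Rm}|^2)'=-2\tau-4\operatorname{div}\operatorname{div}\Phi h .$$
As $(|\mathrm{Ric}|^2)'=2\,\mathrm{scal}'$, we get $\frac12\langle F',\tau\rangle=-\langle\Delta\tau,\tau\rangle-2y$.

Now use $\mathcal H=5\|\mathrm{scal}'\|^2+\langle\mathcal G',h\rangle$ and $3\nabla^*\nabla+6-2\Phi=3L+4\Phi$. Since $h$ is orthogonal to all Hessians,
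$$\begin{aligned}\mathcal H={}&\langle(3L+4\Phi)r,h\rangle+\langle(2+2\Phi)h,h\rangle-4\|B\|^2-2y\\&+\big\langle\big(5(\Delta-1)^2-\tfrac12\Delta(\Delta-1)-\Delta\big)\tau,\tau\big\rangle .\end{aligned}$$
The first term is $\frac12\langle(3L+4\Phi)(L-2)h,h\rangle-2y$. The Ricci identity gives $\|dh\|^2=2\langle(\nabla^*\nabla+M)h,h\rangle$, so the second term is $\|dh\|^2-2\langle(L-2)h,h\rangle$. Collecting terms yields (4.2).

Finally, $2B_{kc}=\omega_{kab}(dh)_{abc}$ and the matrices $\omega_k$ are orthonormal. Bessel's inequality gives $4|B|^2\le|dh|^2$. ∎

**Proposition 4.2.** *There is $c>0$ such that $\mathcal H(h)\ge c\|h\|_{H^2}^2$ whenever $\operatorname{div}h=0$ and $\int\operatorname{tr}h=0$.*

*Proof.* We may pass to the universal cover. By (4.2), $\mathcal H(h)\ge c\|h\|_{H^2}^2-C\|h\|_{H^1}^2$. By Rellich's lemma and $G\times G$-invariance, it suffices to show that the Hermitian extension of $\mathcal H$ is positive on each nonzero such $h$ of a single type $\pi_1\boxtimes\pi_2$.

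If $n=3$, then $F=3|\mathrm{Ric}^\circ|^2$, where $\circ$ denotes the traceless part. So $\mathcal H=5\|(\Delta-1)\tau\|^2+6\|r^\circ\|^2$. If this vanishes, then $\tau=0$, because the first positive eigenvalue is $\frac32$. Then $r=\frac12(\nabla^*\nabla+1)h=0$, so $h=0$.

Now let the rank be at least two, and let $\lambda$ be as in (4.1). Note that $3L-4M=L+2\nabla^*\nabla\ge L$.

*Case 1: $\pi_1$ or $\pi_2$ is trivial.* Applying inversion if necessary, $h$ is left-invariant and traceless. Then $\nabla_ah=[\omega_a,h]$, so $Lh=4Mh$, $B=\pm Mh$ and $\|dh\|^2=6\langle Mh,h\rangle$. Hence
$$\mathcal H=2\langle M(6M-1)h,h\rangle>0,$$
because $M\ge\frac13$ on traceless tensors.

*Case 2: $\lambda>2$ and $\tau=0$.* Positivity is immediate from Lemma 4.1.

*Case 3: $\lambda\ge\frac52$.* Bochner's formula gives $\|\nabla^2\tau\|^2=\lambda(\lambda-1)\|\tau\|^2$. The trace part of $h$ contributes $-\lambda\|\tau\|^2/n$ to $y$. Therefore
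$$4\operatorname{Re}y\le\tfrac32\lambda(\lambda-1)\|\tau\|^2+\tfrac83\|\Phi h^\circ\|^2.$$
Also $\frac12(\lambda-2)(3\lambda-4M)\ge\frac78+\Phi$. Hence
$$\mathcal H\ge\big\langle\big(\tfrac78+\Phi-\tfrac83\Phi^2\big)h^\circ,h^\circ\big\rangle+(3\lambda^2-9\lambda+5)\|\tau\|^2 .$$
The first polynomial is positive on $[-\frac13,\frac23]$, and the second on $[\frac52,\infty)$.

*Case 4: all remaining types.* Both $\pi_i$ are nontrivial, and we claim that $\pi_1=\pi_2^*$ is small. If $\tau\ne0$, then $\pi_1=\pi_2^*$ by Peter–Weyl, and $4c(\pi_1)=\lambda<\frac52$. Otherwise $\lambda\le2$, so $c(\pi_i)\le\frac7{12}$ and both are small. The diagonal centre acts trivially on $G$, so $\pi_1=\pi_2^*$ by Lemma 3.1(2). In particular $\lambda\ge\frac53$.

For an eigenfunction $\varphi$ of this type, the Ricci identity gives
$$\operatorname{div}\nabla^2\varphi=(1-\lambda)d\varphi,\qquad \operatorname{div}\Phi\nabla^2\varphi=-\tfrac12d\varphi .$$
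Thus $\langle M\nabla^2\varphi,\nabla^2\varphi\rangle=\lambda(\lambda-\frac32)\|\varphi\|^2$. Since $Mg_0=0$, the maps $\varphi\mapsto\nabla^2\varphi$ and $\varphi\mapsto\varphi g_0$ are independent. By Frobenius reciprocity and Lemma 3.1(3), their images span the isotypic component. As $\operatorname{div}h=0$,
$$h=\nabla^2\varphi+(\lambda-1)\varphi g_0 .$$
Normalize $\|\varphi\|=1$ and put $\beta=n(\lambda-1)-\lambda>0$. Using $h\perp\nabla^2\varphi$, we find
$$\tau=\beta\varphi,\qquad\|h\|^2=(\lambda-1)\beta,\qquad-4y=4\beta\lambda(\lambda-\tfrac32)\ge\tfrac23\beta\lambda .$$
The second and fourth terms of (4.2) are nonnegative. The first is nonnegative if $\lambda\ge2$. For $\frac53\le\lambda<2$ it is at least
$$-\tfrac32(2-\lambda)(\lambda-1)\beta\lambda\ge-\tfrac13\beta\lambda.$$
So $\mathcal H>0$. ∎

*Proof of Theorem B.* By Lemma 2.1 and rescaling, assume $g=g_0+h$ with $h$ small, $\operatorname{div}h=0$ and $\int\operatorname{tr}h=0$. Then $a_0$ and $a_1$ change by $O(\|h\|_{H^1}^2)=O(\|h\|_\infty\|h\|_{H^2})$. Lemma 2.2 and Proposition 4.2 give
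$$\mathcal F(g)=\tfrac12\mathcal H(h)+O(\|h\|_\infty\|h\|_{H^2}^2)\ge\tfrac c4\|h\|_{H^2}^2 .$$
This proves the inequality and its equality case. ∎

## 5. Stationary paths

From now on $(G,g_0)$ is as in Theorem A. We move $\Delta_g$ to $L^2(g_0)$ by conjugating with $\varrho=(dv_g/dv_{g_0})^{1/2}$, so that
$$\Delta_gf=-\operatorname{div}(g^{-1}df)+\varrho^{-1}\operatorname{div}(g^{-1}d\varrho)\,f.$$
For a smooth path $g_s=g_0+sh+O(s^2)$, write $\Delta_{g_s}=\Delta+sV+s^2W+O(s^3)$. Then
$$Vf=\operatorname{div}(h\,df)+Uf,\qquad U=-\tfrac14\Delta\operatorname{tr}h .$$

Let $\Pi_\lambda$ be the projection onto the $\lambda$-eigenspace of $\Delta$. Let $\mathcal R_\lambda$ be zero on that eigenspace and $(\Delta-\lambda)^{-1}$ on its orthogonal complement. For an irreducible representation $\pi$, let $E_\pi\subset L^2(G)$ be its Peter–Weyl block. Write $\operatorname{tr}_\pi$ for the normalized trace of the compression of an operator to $E_\pi$. It is unchanged when the operator is averaged over $G\times G$.

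Call the path **stationary** if, for all $\lambda$ and all blocks $E_\pi$ in the $\lambda$-eigenspace,
$$\Pi_\lambda V\Pi_\lambda=0,\qquad\operatorname{tr}_\pi(W-V\mathcal R_\lambda V)=0.\tag{5.1}$$
We use two properties of stationary paths.

**(S1)** *Pulling back by the flow of a vector field preserves stationarity, so we may add any Lie derivative of $g_0$ to $h$.*

Indeed, conjugation by $e^{sD}$ replaces $V$ by $V+[D,\Delta]$, and $W$ by $W+[D,V]+\frac12[D,[D,\Delta]]$. When $\Pi_\lambda V\Pi_\lambda=0$, this changes neither $\Pi_\lambda V\Pi_\lambda$ nor $\Pi_\lambda(W-V\mathcal R_\lambda V)\Pi_\lambda$.

**(S2)** *For every Schwartz function $\phi$, the first two derivatives of $\operatorname{Tr}\phi(\Delta_{g_s})$ vanish at $s=0$. The same holds for each $a_k(g_s)$.*

For compactly supported $\phi$, this is second-order perturbation theory. It extends to Schwartz functions because these derivatives are tempered distributions in $\phi$. The heat expansion may be differentiated in a smooth parameter, which gives the last assertion.

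**Proposition 5.1.** *If Theorem A fails for $g_0$, there is a stationary path with $h\neq0$ and $\operatorname{div}h=0$.*

*Proof.* By Lemma 2.1, there are metrics $g_0+h_j$ isospectral to $g_0$, with $h_j\ne0$, $\operatorname{div}h_j=0$ and $\|h_j\|_\infty\to0$. Let $p_j$ be the average of $h_j$ over $G\times G$.

For $k\ge3$, [BGØ] gives
$$a_k=(-1)^k\int\big(b_k|\nabla^{k-2}\mathrm{scal}|^2+b_k'|\nabla^{k-2}\mathrm{Ric}|^2\big)+\int \mathcal E_k ,$$
where $b_k,b_k'>0$ and $\mathcal E_k$ is at least cubic in the curvature and its derivatives. The second variation of $\int \mathcal E_k$ places at most $2k-2$ derivatives in total on the two factors $h$. For divergence-free $h$, up to lower-order terms, $\mathrm{scal}'=\Delta\operatorname{tr}h$ and $2\,\mathrm{Ric}'=\nabla^*\nabla h-\nabla^2\operatorname{tr}h$. Elliptic estimates and interpolation therefore give
$$(-1)^ka_k''(h)\ge c\|h\|_{H^k}^2-C\|h\|_{L^2}^2 .$$
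By invariance, $a_k'(h_j)=a_k'(p_j)$. Since $a_k(g_0+h_j)=a_k(g_0)$, Lemma 2.2 yields, for each $k$ and all large $j$,
$$\|h_j\|_{H^k}^2\le C_k\big(\|h_j\|_{L^2}^2+|p_j|\big).\tag{5.2}$$
In particular $h_j\to0$ in $C^\infty$.

Put $\epsilon_j=\|h_j\|_{H^2}$ and $A_j=\Delta_{g_0+h_j}-\Delta$. Fix an eigenvalue $\lambda$. Its multiplicity is the same for both metrics, so for large $j$ the Schur complement of $\Delta+A_j-\lambda$ on the range of $\Pi_\lambda$ vanishes:
$$\Pi_\lambda A_j\Pi_\lambda=\Pi_\lambda A_j\mathcal R_{\lambda,j}A_j\Pi_\lambda .\tag{5.3}$$
Here $\mathcal R_{\lambda,j}$ is the inverse of the complementary block, and $\mathcal R_{\lambda,j}\to\mathcal R_\lambda$ in norm. The right side is $O(\epsilon_j^2)$.

Let $V(h_j)$ and $W(h_j)$ be the linear and quadratic parts of $A_j$. Then
$$\operatorname{tr}_\pi A_j=\operatorname{tr}_\pi V(p_j)+\operatorname{tr}_\pi W(h_j)+o(\epsilon_j^2).\tag{5.4}$$
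Hence $\operatorname{tr}_\pi V(p_j)=O(\epsilon_j^2)$ for each $\pi$. For bi-invariant $p$, the operator $V(p)$ is scalar on each block, and these scalars determine $p$. Such $p$ form a finite-dimensional space, so $|p_j|=O(\epsilon_j^2)$.

By (5.2), along a subsequence $h_j/\epsilon_j\to h$ in $C^\infty$ and $p_j/\epsilon_j^2\to p$. The limit $h$ is divergence-free and $\|h\|_{H^2}=1$. Passing to the limit in (5.3) and (5.4) shows that $g_0+sh+s^2p$ is stationary. ∎

A divergence-free Lie derivative of $g_0$ is zero. So Theorem A follows from the next result, which is proved in §§6–8.

**Theorem 5.2.** *The initial velocity $h$ of a stationary path is a Lie derivative of $g_0$.*

## 6. Fourier modes on flats

Let $T$ be a maximal torus, and identify $\mathfrak t$ with $\mathfrak t^*$. Let $\Gamma=\ker(\exp|_{\mathfrak t})$, and let $\Lambda=\{\mu:\langle\mu,\Gamma\rangle\subset2\pi\mathbb Z\}$ be the weight lattice. Let $\rho$ be the half-sum and $\varpi$ the product of the positive roots. The blocks $E_\pi$ correspond to the regular Weyl orbits of points $\nu\in\Lambda+\rho$, with
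$$\lambda=|\nu|^2-|\rho|^2,\qquad \dim E_\pi=\varpi(\nu)^2/\varpi(\rho)^2.$$

We need the following fact.

**(K)** *If $K$ is a classical pseudodifferential operator on $G$, then $\operatorname{tr}_\pi K$ is, up to a rapidly decreasing error, a Weyl-invariant classical symbol evaluated at $\nu$. Its principal part is the $G\times G$-average of the principal symbol of $K$.*

To see this, note that the average of $K$ is convolution with a central distribution $\kappa$, which we may cut off near the identity. Let $J$ be the Jacobian of $\exp$. By Kirillov's character formula, the eigenvalue on $E_\pi$ is the Euclidean Fourier transform of $J^{1/2}\cdot(\kappa\circ\exp)$ at $\nu$. This is a symbol of the stated kind.

For $x,y\in G$, pull $h$ back by the flat $T\to G$, $z\mapsto xzy$. At $z=\exp H$, expand the result as
$$\sum_{\mu\in\Lambda}\hat h_\mu(\xi)e^{i\langle\mu,H\rangle}.$$
Each $\hat h_\mu$ is a complex quadratic form on $\mathfrak t$, depending on $(x,y)$.

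**Lemma 6.1.** *For a stationary path, on every flat, $\hat h_0=0$. Moreover, $\hat h_\mu$ vanishes on $\mu^\perp$ whenever $\mu$ is not proportional to a root.*

*Proof.* Put $w_\mu(\xi)=\iint|\hat h_\mu(\xi)|^2\,dx\,dy$, using probability Haar measures. These are nonnegative quartic polynomials, rapidly decreasing in $\mu$.

*Step 1: the wave trace.* Let $P_s=(\Delta_{g_s}+1)^{1/2}$, and let $P,P',P''$ be its value and derivatives at $0$. By (S2) and Duhamel's formula, the distribution $\operatorname{Tr}(K_te^{itP})$ vanishes for $t>0$, where
$$K_t=P''+i\int_0^tP'e^{iuP}P'e^{-iuP}\,du .$$
The operators $P'$ and $P''$ have order one, and $P'$ has principal symbol $-h(\xi,\xi)/(2|\xi|)$. By Egorov's theorem, $K_t$ is a smooth family of classical operators of order two. By Parseval's identity, its averaged principal symbol on $\mathfrak t$ is
$$b_t^0(\xi)=\frac{i}{4|\xi|^2}\sum_\mu w_\mu(\xi)\int_0^te^{iu\langle\mu,\xi\rangle/|\xi|}\,du .$$
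The eigenvalue of $P$ is $|\nu|$ plus a symbol of order $-1$. So (K) shows that
$$\sum_{\nu\in\Lambda+\rho}\varpi(\nu)^2b_t(\nu)e^{it|\nu|}$$
is smooth for $t>0$, where $b_t$ is a classical symbol with principal part $b_t^0$.

Fix a length $\ell>0$ of a vector in $\Gamma$. Pair this sum with $\chi(t)e^{-i\sigma t}$, where $\chi$ is a cutoff near $\ell$ that excludes all other lengths, and let $\sigma\to\infty$. Apply Poisson summation and rescale by $\sigma$. Each $\gamma\in\Gamma$ then contributes $e^{i\langle\rho,\gamma\rangle}$ times an oscillatory integral with phase
$$\sigma\big(t(|\xi|-1)-\langle\xi,\gamma\rangle\big).$$
A critical point occurs only if $|\gamma|=\ell$, at $(t,\xi)=(\ell,\gamma/\ell)$. It is nondegenerate, and the determinant and signature of its Hessian depend only on $\ell$. At this point the $u$-integral in $b^0_t$ equals $\ell$ if $\mu\perp\gamma$, and $0$ otherwise. The leading stationary-phase coefficient must vanish, so
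$$\sum_{\gamma\in\Gamma,\ |\gamma|=\ell}e^{i\langle\rho,\gamma\rangle}\varpi(\gamma)^2\sum_{\mu\perp\gamma}w_\mu(\gamma)=0 .\tag{6.1}$$

*Step 2: removing the signs.* The factors $e^{i\langle\rho,\gamma\rangle}=\pm1$ could cause cancellation; compare [Su]. A second Poisson summation removes them.

Let $Q_\mu$ be the restriction of $\varpi^2w_\mu$ to $\mu^\perp$, where $0^\perp=\mathfrak t$. The $Q_\mu$ are nonnegative and homogeneous of a common degree $d$. The group $\Gamma\cap\mu^\perp$ is a full lattice in $\mu^\perp$; let $v_\mu$ be its covolume.

Multiply (6.1) by $e^{-\ell^2/4z}$, with $\operatorname{Re}z=1$, and sum over $\ell$. Poisson summation on each lattice $\Gamma\cap\mu^\perp$, followed by division by $(2iz)^d$, gives
$$\sum_\mu(4\pi z)^{\frac12\dim\mu^\perp}\Big(\frac1{v_\mu}\sum_{\eta\in\Lambda_\mu}Q_\mu(\eta)e^{-z|\eta|^2}+O\big(\|Q_\mu\|/|z|\big)\Big)=0 .\tag{6.2}$$
Here $\Lambda_\mu\subset\mu^\perp$ is a coset of the dual lattice. The error is uniform in $\mu$, because Poisson summation also gives
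$$v_\mu^{-1}\sum_{\eta\in\Lambda_\mu}e^{-|\eta|^2/2}\le C\sum_{\gamma\in\Gamma}e^{-|\gamma|^2/2}.$$

Let $\operatorname{Im}z\to\infty$. The term $\mu=0$ carries the highest power of $z$, so $\sum_\eta Q_0(\eta)e^{-z|\eta|^2}\to0$. This function is almost periodic in $\operatorname{Im}z$, so it vanishes identically. At $z=1$ all its terms are nonnegative. Thus $Q_0$ vanishes on a lattice coset, and so $Q_0=0$.

All remaining terms of (6.2) carry the same power of $z$. The same argument applied to their sum gives $Q_\mu=0$ for every $\mu$. Finally, $\varpi$ vanishes identically on $\mu^\perp$ only when $\mu$ is a nonzero multiple of a root. ∎

## 7. A normal form

Lift to a finite central cover $G_0\times G_1\times\dots\times G_m$. Here $G_0$ is a torus, possibly trivial, the other factors are simple, and the metric is a product. Every gauge change below is canonical, so it descends to $G$.

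Regard symmetric tensors as fibrewise polynomial functions on the tangent bundle. Write $h=\sum_{i\le j}h_{ij}$ according to the factors, and set $h_{ji}=h_{ij}$. Let $X_i$ be the geodesic vector field of $G_i$. The $X_i$ commute, and they are skew-symmetric for Liouville measure weighted by $e^{-|\xi|^2}$. We use that inner product in this section.

The Lie derivatives of $g_0$ are the tensors $(\sum X_i)Y$, with $Y$ a 1-form. On tensors of fixed degree on $G_i$, the kernel of $X_i$ is the finite-dimensional space of Killing tensors. Let $\bar h_i$ be the average of $h_{ii}$ over the variables other than $x_i$.

**Lemma 7.1.** *After adding a Lie derivative to $h$, the following hold.*

1. *Each $\bar h_i$ is orthogonal to the Lie derivatives of the metric of $G_i$, and $\bar h_0=0$.*
2. *There is a finite expansion $h_{ii}=\bar h_i+\sum_a\varphi_{ia}\kappa_{ia}$. The $\kappa_{ia}$ are Killing 2-tensors on $G_i$. Each $\varphi_{ia}$ has mean zero and is a sum of functions of single variables $x_k$, with $k\ne0,i$.*
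3. *$\zeta_i:=\sum_{j\ne i}\operatorname{div}_jh_{ij}=0$ for all $i$.*

*Proof.* The operator $X_i$ on 1-forms of $G_i$ has injective symbol. Treating the other variables as parameters, we can therefore write $h_{ii}=X_iY_i+h_{ii}'$ smoothly and uniquely, with $Y_i$ orthogonal to the Killing forms and $h'_{ii}$ orthogonal to $X_i(\text{1-forms})$. Subtract $(\sum X_i)(\sum Y_i)$ from $h$. Now $h_{ii}\perp X_i(\text{1-forms})$ for all values of the other variables.

By Lemma 6.1, the Fourier coefficient of $\bar h_0$ at $\mu\ne0$ is divisible by the linear form $\mu$, and the coefficient at $0$ vanishes. So every Fourier mode of $\bar h_0$ lies in the image of $X_0$. Hence $\bar h_0=0$, which proves part 1.

For $i\ne j$ we claim that
$$X_iX_j\big(X_j^2h_{ii}-X_iX_jh_{ij}+X_i^2h_{jj}\big)=0.\tag{7.1}$$
Every tangent vector lies in a flat. On that flat, put $a=\langle\mu,\xi_i\rangle$ and $b=\langle\mu,\xi_j\rangle$. The $\mu$-th Fourier coefficient of the left side is $ab\,\hat h_\mu(b\xi_i-a\xi_j)$. If $ab\ne0$, then $\mu$ is not proportional to a root. Since $b\xi_i-a\xi_j\in\mu^\perp$, Lemma 6.1 proves the claim.

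Apply $X_j$ to the bracket in (7.1). The result has the form $X_j^3h_{ii}+X_i\alpha$, with $\alpha$ linear in $\xi_i$. It is killed by $X_i$, so it is orthogonal to $X_i\alpha$ on $TG_i$. The same is true of $X_j^3h_{ii}$, by our gauge. Hence $X_i\alpha=0$ and $X_j^3X_ih_{ii}=0$. Skew-symmetry gives
$$X_jX_ih_{ii}=0\qquad(j\ne i).\tag{7.2}$$
Thus $h_{ii}-\bar h_i$ is a Killing tensor in $x_i$.

Now suppose $\mu$ has a nonzero component in $\mathfrak t_0$ and $i\ne0$, or that $\mu$ has nonzero components in two factors other than $G_i$. Then $\hat h_\mu(\xi_i)=0$ for all $\xi_i\in\mathfrak t_i$. This follows from (7.2) if $\langle\mu,\xi_i\rangle\ne0$, and from Lemma 6.1 otherwise. So $X_0h_{ii}=0$ for $i\neq0$, and $X_kX_lh_{ii}=0$ for distinct $i,k,l$. This proves part 2.

By (7.1) and (7.2), $(X_iX_j)^2h_{ij}=0$, so $X_iX_jh_{ij}=0$. Thus $X_ih_{ij}$ is a Killing form in $x_j$, and is therefore divergence-free in $x_j$. It follows that $\zeta_i$ is a Killing form in $x_i$. Its coefficients have mean zero in the other variables.

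Put $Y_i=(\sum_{j\ne i}\Delta_j)^{-1}\zeta_i$ and add $(\sum_jX_j)Y_i$ to $h$. This makes $\zeta_i$ zero. Since $X_iY_i=0$ and $\operatorname{div}_iY_i=0$, it changes neither the diagonal blocks nor the other $\zeta_j$. Doing this for each $i$ proves part 3. ∎

## 8. Proof of Theorem 5.2

By (S1), we may assume that $h$ is in the form of Lemma 7.1. We show that $h=0$.

Let $\bar G_i$ be the quotient of $G$ by the image of the factors other than $G_i$. Functions on $\bar G_i$ are the functions on $G$ that depend only on $x_i$, and its Peter–Weyl blocks are blocks of $G$. For such a function $f$, Lemma 7.1 gives
$$Vf=\bar Vf+Af+U^\perp f,\tag{8.1}$$
where
$$\bar Vf=\operatorname{div}(\bar h_i\,df)+\bar Uf,\qquad Af=\sum_a\varphi_{ia}\hat\kappa_{ia}f,\qquad\hat\kappa f=\operatorname{div}(\kappa\,df).$$
Here $\bar U$ is the average of $U$ over the other variables, and $U^\perp=U-\bar U$. The first term of (8.1) lies in $L^2(\bar G_i)$, and the other two are orthogonal to that space. The operator $\mathcal R_\lambda$ preserves this splitting. For $k\ge1$, the spectrum of $G_k$ lies in $c_k\mathbb Z$ for some $c_k>0$.

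**Step 1: $h_{ii}=\bar h_i$.**

Suppose not. Choose the expansion in Lemma 7.1(2) so that the $\varphi_{ia}$ are linearly independent and the $\kappa_{ia}$ are nonzero. The $G_i\times G_i$-average of $\kappa_{i1}^2$ is a nonzero polynomial on $\mathfrak t_i$. Fix a regular $\xi\in\mathfrak t_i$ at which it is positive, and which is orthogonal to no nonzero weight. We test (5.1) on blocks of $\bar G_i$ with parameters $\nu=N\xi+O(1)$, as $N\to\infty$. Then $\lambda\asymp N^2$.

*(a) The parameters can be chosen so that $\operatorname{tr}_\pi(U^\perp\mathcal R_\lambda U^\perp)=O(1)$.*

By Lemma 7.1, $U^\perp$ is a finite sum of products $u(x_j)v(x_k)$, with $j\ne k$, $k\ge1$, and $u$ in a single Peter–Weyl block. For $f\in E_\pi$, consider the eigenvalues of $\Delta-\lambda$ that occur in $uvf$.

- If $j\ne i$, they lie in a fixed coset of $c_k\mathbb Z$.
- If $j=i$, they lie in the cosets $2\langle\mu,\nu\rangle+|\mu|^2+c_k\mathbb Z$, with $\mu$ in a fixed finite set of weights.

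So all these eigenvalues lie in cosets $\vartheta(\nu)$, for finitely many affine maps $\vartheta$ from the shifted weight lattice of $\bar G_i$ to circles $\mathbb R/c_k\mathbb Z$.

If $\vartheta$ has finite image, the nonzero elements of its cosets are bounded away from zero. If it has infinite image, its zero set is empty or a coset of a sublattice of lower rank. Hence some $\nu^*$ is a zero of none of the maps with infinite image. By compactness of the torus, the set of $\nu$ for which every $\vartheta(\nu)$ is close to $\vartheta(\nu^*)$ is relatively dense. Choose $\nu=N\xi+O(1)$ in this set. All nonzero denominators are then bounded away from zero, which proves (a).

*(b) $\operatorname{tr}_\pi(\bar V\mathcal R_\lambda\bar V)=o(\lambda^2)$.*

If $i=0$, then $\bar V=0$. Indeed, $\bar h_0=0$, and $\operatorname{tr}h$ is independent of $x_0$ because Killing tensors on a flat torus are constant.

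If $i\ge1$, then $\|\mathcal R_\lambda\|\le1/c_i$ on $L^2(\bar G_i)$. Approximate the coefficients of $\bar V$ within $\epsilon$ in $C^1$ by finite sums of matrix coefficients. This changes the trace by $O(\epsilon\lambda^2)$. The approximating operator maps $E_\pi$ into blocks with parameters $\nu+\mu$, with $\mu$ in a finite set. For $\mu=0$, the operator $\mathcal R_\lambda$ vanishes on that block. For $\mu\ne0$, the denominator $2\langle\mu,\nu\rangle+|\mu|^2$ tends to infinity in absolute value. This proves (b).

*(c) $\operatorname{tr}_\pi(A^*\mathcal R_\lambda A)\ge c\lambda^2$ for large $N$.*

Carter [C] proved that if $\kappa$ is a Killing 2-tensor on an Einstein manifold, then $\hat\kappa$ commutes with the Laplacian. Hence
$$\mathcal R_\lambda Af=\sum_a(\Delta^{-1}\varphi_{ia})\,\hat\kappa_{ia}f .$$
The matrix $\langle\Delta^{-1}\varphi_{ia},\varphi_{ib}\rangle$ is positive definite, so $\langle\mathcal R_\lambda Af,Af\rangle\ge c\|\hat\kappa_{i1}f\|^2$. Now (c) follows from (K) and the choice of $\xi$. The same formula shows that the cross terms between $A$ and $U^\perp$ are $O(\lambda)$.

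Together these estimates give $\operatorname{tr}_\pi(V\mathcal R_\lambda V)\ge c'\lambda^2$. But $\operatorname{tr}_\pi W=O(\lambda)$, since $W$ has order two. This contradicts (5.1).

**Step 2: $\bar h_i=0$ for $i\ge1$.**

By Step 1, $A=0$, and $\bar V$ is the first variation of the Laplacian of $\bar G_i$ in the direction $\bar h_i$. Also $U^\perp$ is independent of $x_i$, so its contribution to $\operatorname{tr}_\pi(V\mathcal R_\lambda V)$ does not depend on $\pi$.

Since $\mathfrak g_i$ is simple, every bi-invariant differential operator of order at most two acts on $C^\infty(\bar G_i)$ as an affine function of $\Delta$. Apply this to the average of $W$. By (5.1), $\operatorname{tr}_\pi(\bar V\mathcal R_\lambda\bar V)$ is then an affine function of $\lambda$.

Let $g_i$ be the metric of $\bar G_i$, and consider the path $g_i+s\bar h_i+s^2bg_i$ on that group. It satisfies the first condition in (5.1). The expression in the second condition is affine in $\lambda$. Its constant term vanishes, because the lowest eigenvalue stays zero. Its slope vanishes for a suitable $b\in\mathbb R$. For that $b$, the path is stationary.

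By (S2), $\int\operatorname{tr}\bar h_i=0$ and $\mathcal H(\bar h_i)=0$. The form $\mathcal H$ is unchanged by adding Lie derivatives, since it is the Hessian of a diffeomorphism-invariant functional at a critical point. So Proposition 4.2, after rescaling, shows that the divergence-free part of $\bar h_i$ vanishes. Thus $\bar h_i$ is a Lie derivative, and it is zero by Lemma 7.1(1).

**Step 3: the mixed blocks vanish.**

Now every $h_{ii}$ is zero. So $\operatorname{tr}h=0$, and $V$ annihilates each $C^\infty(\bar G_i)$ by (8.1). By (5.1), the average of $W$ annihilates these spaces too.

Write $g_s^{-1}=g_0^{-1}-sh+s^2q+O(s^3)$. The principal symbol of $W$ is $q$. So every diagonal block of the average of $q$ vanishes, and $\int\operatorname{tr}q=0$. Expanding the determinant gives
$$\operatorname{vol}(g_s)=\operatorname{vol}(g_0)+s^2\int\big(\tfrac14|h|^2-\tfrac12\operatorname{tr}q\big)+O(s^3).$$
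By (S2), the coefficient of $s^2$ is zero. Hence $h=0$.

This proves Theorem 5.2 and, with Proposition 5.1, Theorem A. ∎
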